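# Checkerboard polygons, domino tilings, and spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** This note determines, up to a factor $1+o(1)$, the number of domino tilings of a large polygon with horizontal and vertical sides, whatever the parities of its side lengths. The dependence on the shape is an explicit product in the Schwarz–Christoffel parameters, and each reflex corner costs the $1/18$th power of the diameter.

&nbsp;

Name the cells of an infinite checkerboard by their centers $(x,y)\in\mathbb Z^2$. A cell is *white* if $x+y$ is odd and *black* otherwise; a black cell is *even* or *odd* according to the parity of $x$. A *board* $R$ is the set of cells inside a simple polygon whose sides follow the grid lines, and $Z(R)$ is the number of its domino tilings.

Each corner of $R$ singles out one of the four cells that touch it: the inside one if the corner is convex, the outside one if it is reflex. The *type* of the corner tells whether it is convex or reflex, and whether this cell is white, even, or odd. We give the corner the color of its cell. For the $j$th corner let
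$$\beta_j=\begin{cases}+\frac12&\text{if it is convex,}\\ -\frac12&\text{if it is reflex;}\end{cases}\qquad
\varepsilon_j=\begin{cases}+1&\text{if it is black convex or white reflex,}\\ -1&\text{otherwise.}\end{cases}$$
Then $\sum\beta_j=2$. Distributing a quarter of each cell to each of its vertices shows that the black cells outnumber the white ones by $\frac14\sum\varepsilon_j$. We assume that the board is *balanced*, $\sum\varepsilon_j=0$, since otherwise $Z(R)=0$.

The product formula of Kasteleyn [13] and Temperley and Fisher [19] implies that balanced rectangles of bounded aspect ratio satisfy
$$\log Z(R)=\frac G\pi\operatorname{area}(R)-\sigma\operatorname{per}(R)+O(1),\qquad \sigma=\frac{\log(1+\sqrt2)}4-\frac G{2\pi},\tag1$$
where $G$ is Catalan's constant and per is the perimeter; see Ferdinand [8]. Products are also known for the tilings of Aztec diamonds [7], and Knuth [15] found them for the spanning trees of checkerboard graphs. None is known even for a board shaped like the letter L.

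Cohn, Kenyon, and Propp [4] obtained the leading term of $\log Z$ for general regions. Kenyon [14] reached the constant term for *Temperleyan* regions, in which all corners belong to one class of black cells and one boundary cell is removed. Russkikh [17] described the height fluctuations when the corners have both colors, and [9; 10; 12] give expansions for determinants of lattice Laplacians. I have not found the number of tilings of a general board in this literature. We will see that it has a closed form.

Let $\varphi$ map the upper half-plane conformally onto a rectilinear polygon $P$, with $\varphi(\infty)$ not a corner. Then $\varphi'(z)=A\prod_j(z-x_j)^{-\beta_j}$ for certain real $x_j$. Put $\ell_j=|A|\prod_{i\ne j}|x_i-x_j|^{-\beta_i}$ and
$$\Psi(P)=|A|^{1/12}\prod_{j\text{ convex}}\ell_j^{-1/48}\prod_{j\text{ reflex}}\ell_j^{-5/144}\prod_{i<j}|x_i-x_j|^{\varepsilon_i\varepsilon_j/16}.\tag2$$
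Substituting a Möbius transformation shows that $\Psi$ does not depend on the choice of $\varphi$. If $P$ has $r$ reflex corners it has $r+4$ convex ones, so $\Psi(tP)=t^{-r/18}\Psi(P)$.

Fix $P$, together with a balanced assignment of types to its corners. Throughout, $R=R_n$ is a board with these types whose corners are within bounded distance of those of $2nP$. Our goal, Corollary 1 below, is the formula
$$Z(R)\sim\kappa\,\Psi(R)\exp\Bigl(\frac G\pi\operatorname{area}(R)-\sigma\operatorname{per}(R)\Bigr),\qquad n\to\infty,\tag3$$
in which $\kappa>0$ depends only on the cyclic sequence of corner types. We assume from now on that $n$ is large.

The first step trades tilings for trees. Call a side of $R$ *free* if the row or column of cells just inside it has an even coordinate, and *fixed* otherwise. The two sides at a corner are of different kinds exactly when the corner is white. If there are $k$ white reflex corners, the equations $\sum\beta_j=2$ and $\sum\varepsilon_j=0$ give $k+2$ white convex corners. So the boundary consists of $k+1$ free arcs alternating with $k+1$ fixed arcs $\alpha_0,\dots,\alpha_k$.

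Move each free side half a cell inward and each fixed side half a cell outward, and call the new polygon $\Omega$. Its sides pass through even cells. We regard the even cells as a square lattice of unit mesh, so that $\Omega$ is a lattice polygon close to $nP$. The lattice squares in $\Omega$ correspond to the odd cells of $R$. The lattice edges in $\Omega$ that do not run along fixed sides correspond to the white cells of $R$; these will be called *active*.

Let $V$ be the set of lattice points of $\Omega$ that are not on the closed fixed arcs, and let $b_1,\dots,b_k$ be the white reflex corners of $\Omega$. The even cells of $R$ are the points of $V$ together with the $b_j$.

Write $\nabla^2f(x)=\sum(f(x')-f(x))$, summed over the active edges $xx'$. Let $L$ be the matrix of $-\nabla^2$ on functions on $V$, extended by zero. Thus $\det L$ counts the spanning trees of the graph in which all fixed arcs are merged into one vertex. Let $h_i$ satisfy $\nabla^2h_i=0$ on $V$, with $h_i=1$ on $\alpha_i$ and $h_i=0$ on the other fixed arcs. Finally, let $M$ be the $k\times k$ matrix with entries $M_{ji}=\nabla^2h_i(b_j)$, for $1\le i,j\le k$.

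**Theorem 1.** $Z(R)=\det L\cdot|\det M|$.

**Proof.** In the lattice graph of $\Omega$, delete the $k$ fixed edges that end at $b_1,\dots,b_k$, and contract what remains of each $\alpha_i$ to a vertex. The result is a connected plane graph $\Gamma$ whose edges are the white cells of $R$. Its bounded faces are the odd cells, except for $k$ *special* ones that the deletions have joined to the outer face.

Orient the edges. Let $D$ be the signed edge–vertex incidence matrix of $\Gamma$, without the column of $\alpha_0$, and let $D_0$ consist of its columns that belong to even cells of $R$. To each odd cell assign the column that records the counterclockwise boundary of its square, restricted to active edges. Let $C$ consist of these columns for the ordinary odd cells, and $S$ for the special ones.

The matrix $K=(D_0\;S\;C)$ is a signed white–black adjacency matrix of $R$. In any $2\times2$ block of cells, the two white cells make opposite contributions to the inner product of the columns of the two black cells. So the four signs have product $-1$, and Kasteleyn's theorem [13] gives $Z(R)=|\det K|$.

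The matrix $(D\;C)$ is square by Euler's formula, and $C^TD=0$. The matrix tree theorem, applied to $\Gamma$ and to its dual, shows that $\det D^TD$ and $\det C^TC$ both equal the number $\tau$ of spanning trees of $\Gamma$. Hence $|\det(D\;C)|=\tau$. Now
$$K^T(D\;C)=\begin{pmatrix}J&*\\0&C^TC\end{pmatrix},\qquad J=\begin{pmatrix}D_0^TD\\S^TD\end{pmatrix},$$
so $Z(R)=|\det J|$.

Applied to a function $f$ on the vertices of $\Gamma$, the rows of $J$ produce $-\nabla^2f$ at the even cells, and the $k$ differences $\pm(f(b_j)-f(\alpha_{i(j)}))$. Here $\alpha_{i(j)}$ is the arc that ends at $b_j$. Taking these differences as new variables is a unimodular substitution. It reduces $J$ to the matrix of $-\nabla^2$ on functions with $f(b_j)=f(\alpha_{i(j)})$. That matrix has $L$ as a block, with Schur complement $-M$. ∎

The two factors in Theorem 1 have continuous analogs. Let $\Delta_P$ be the positive Laplacian on $P$, with Dirichlet conditions on the fixed arcs and Neumann conditions on the free arcs. Let $0<\lambda_1\le\lambda_2\le\cdots$ be its eigenvalues, put $\zeta(s)=\sum\lambda_j^{-s}$, and define $\det\Delta_P=e^{-\zeta'(0)}$.

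**Theorem 2.** *There are absolute constants $c_1,c_2,c_3$, and a number $c_4$ that depends only on how many corners there are of each type, such that*
$$\log\det L=c_1\operatorname{area}(R)+c_2\operatorname{free}(R)+c_3\operatorname{fixed}(R)+c_4+\log\det\Delta_{nP}+o(1).$$
*Here $\operatorname{free}(R)$ and $\operatorname{fixed}(R)$ are the total lengths of the free and the fixed sides.*

**Proof.** We begin by comparing the eigenvalues $\nu_1\le\nu_2\le\cdots$ of $n^2L$ with the $\lambda_j$. The polygon $\Omega/n$ is the image of $P$ under a side-preserving diffeomorphism that is $O(1/n)$ from the identity in $C^2$. Transplanting functions by this map changes Rayleigh quotients by a factor $1+O(1/n)$, so we may identify the two polygons.

For a lattice function $f$, let $E(f)$ be the sum of its squared differences over active edges, and let $\|f\|^2=n^{-2}\sum f^2$. Cut each square by a diagonal and let $\tilde f$ be the piecewise linear interpolant. If $f$ is constant on each fixed arc, then $\int|\nabla\tilde f|^2$ is $E(f)$ with the edges along free sides given half weight. Comparing $\tilde f$ with $f$ square by square, and using the trace inequality for the boundary vertices, we get
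$$\int|\nabla\tilde f|^2\le E(f),\qquad\int\tilde f^{\,2}=\|f\|^2+O(1/n)\bigl(\|f\|^2+E(f)\bigr).\tag4$$

In the other direction we use three standard estimates.

* Functions in the domain of $\Delta_P$ satisfy $\|F\|_{H^{5/4}}\le C\|\Delta_PF\|_2$, because their worst singularity at a corner has exponent $1/3$ [11, Chapter 4].
* If $f$ is the restriction of $F\in H^{5/4}$ to the lattice, then $\|F-\tilde f\|_{H^1}\le Cn^{-1/4}\|F\|_{H^{5/4}}$ [6].
* The integral of $|\nabla F|^2$ over the boundary strip of width $1/n$ is at most $Cn^{-1/2}\|F\|^2_{H^{5/4}}$, by the fractional Hardy inequality.

The last two imply that
$$E(f)=\int|\nabla F|^2+O(n^{-1/4})\|F\|^2_{H^{5/4}}.\tag5$$
Apply the minimax principle with (4) to the span of the first $j$ discrete eigenvectors, and with (4) and (5) to the span of the first $j$ eigenfunctions. This gives $\nu_j=\lambda_j+O(n^{-1/4}\lambda_j^2)$ whenever $\lambda_j\le n^{1/50}$. By Weyl's law there are $O(n^{1/50})$ such $j$.

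Put $\delta=n^{-1/100}$, $T=\delta n^2$, and $\Theta(t)=\operatorname{tr}e^{-tL}$. The remaining eigenvalues are negligible at times $t\ge\delta$, so for some $c>0$ we have
$$\Theta(n^2t)=\operatorname{tr}e^{-t\Delta_P}+O(n^{-1/6}e^{-ct})\qquad(t\ge\delta).\tag6$$

Next consider $t\le2T$. The diagonal entry of $e^{-tL}$ at a point is the return probability of a random walk. It agrees with the same probability in the plane, half-plane, or infinite wedge that coincides with $\Omega$ within distance $cn$ of the point, unless the walk travels that far. The resulting error in $\Theta(t)$ is $O(t\,e^{-n^c})$. Summing over the points gives, with this error,
$$\Theta(t)=a\,\vartheta_a(t)+l_+\vartheta_+(t)+l_-\vartheta_-(t)+\vartheta_c(t).\tag7$$
Here $a$ is the area of $\Omega$, and $l_+,l_-$ are the lengths of its free and fixed sides. The functions $\vartheta_a,\vartheta_\pm$ are universal, and $\vartheta_c$ is a sum of one universal function for each corner, depending on its type. The local central limit theorem and the method of images give
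$$\vartheta_a(t)=\frac1{4\pi t}+O(t^{-2}),\qquad\vartheta_\pm(t)=\pm\frac1{8\sqrt{\pi t}}+O(t^{-1}).\tag8$$

The same localization applies to $\Delta_P$, where the wedge terms are constant by scale invariance. It yields the familiar expansion
$$\operatorname{tr}e^{-t\Delta_P}=\frac{\operatorname{area}(P)}{4\pi t}+\frac{\operatorname{free}(P)-\operatorname{fixed}(P)}{8\sqrt{\pi t}}+\zeta(0)+O(t)\qquad(t\to0).\tag9$$
Comparing (6)–(9) for $T\le t\le2T$ shows that $\vartheta_c(t)=\zeta(0)+O(n^{-c})$ in that range. Every large $t$ lies in such a range for some $n$. Hence $\vartheta_c(t)=\zeta(0)+O(t^{-c'})$ with $c'>0$.

Finally,
$$\log\det L=\int_0^\infty\bigl(\Theta(0)e^{-t}-\Theta(t)\bigr)\frac{dt}t .$$
Put $X=\operatorname{area}(P)/(4\pi\delta)+(\operatorname{free}(P)-\operatorname{fixed}(P))/(4\sqrt{\pi\delta})$. By (7) and (8), the integral over $(0,T)$ is
$$c_aa+c_+l_++c_-l_-+c_c+X-\zeta(0)\log T+o(1),$$
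where $c_a,c_\pm$ are absolute and $c_c$ depends only on $\vartheta_c$. By (6), (9), and the Mellin representation of $\zeta$, the integral over $(T,\infty)$ is
$$\log\det\Delta_P-X+\zeta(0)(\log\delta+\gamma)+o(1),$$
where $\gamma$ is Euler's constant. Add the two, and note that $\log\det\Delta_{nP}=\log\det\Delta_P-2\zeta(0)\log n$. The quantities $a,l_+,l_-$ are linear combinations of $\operatorname{area}(R)$, $\operatorname{free}(R)$, $\operatorname{fixed}(R)$, and the numbers of corners of each type. ∎

Call a function on $P$ *admissible* if it is harmonic with finite energy, is constant on each fixed arc, and has zero normal derivative on the free arcs. Let $H_i$ be the admissible function that equals $1$ on $\alpha_i$ and $0$ on the other fixed arcs. At the $j$th white reflex corner take polar coordinates $(\rho,\theta)$, with $\theta=0$ on the fixed side. Separation of variables gives
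$$H=\text{constant}+\mu_j(H)\,\rho^{1/3}\sin(\theta/3)+O(\rho)\tag{10}$$
for admissible $H$, and this defines a linear functional $\mu_j$.

**Theorem 3.** *There is an absolute constant $c_5>0$ such that $n^{1/3}M_{ji}\to c_5\,\mu_j(H_i)$.*

**Proof.** The function $h_i$ minimizes $E$ among lattice functions with its values on the fixed arcs. Since $H_i\in H^{5/4}$, relations (4) and (5) show that $\tilde h_i$ has energy at most $\int|\nabla H_i|^2+o(1)$. Therefore $\tilde h_i\to H_i$ in $H^1$.

A lattice harmonic function extends by odd reflection across a fixed side, after its boundary value is subtracted. It extends by even reflection across the line half a step outside a free side. So the interior estimates for lattice harmonic functions hold up to the sides, and $h_i\to H_i$ uniformly away from the corners.

Consider now the infinite lattice wedge of angle $3\pi/2$, with apex $b$, one fixed side, and one free side. Center polar coordinates where its two lines of reflection meet. Let $\Phi=\rho^{1/3}\sin(\theta/3)$, except that $\Phi(b)=0$. This function has both reflection symmetries, so Taylor's formula gives $\nabla^2\Phi=O(\rho^{-11/3})$ off the fixed side.

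Poincaré's inequality on dyadic annuli gives $\sum\psi^2/\rho^2\le C\,E(\psi)$ for functions $\psi$ that vanish on the fixed side. Since $\sum\rho^2(\nabla^2\Phi)^2<\infty$, there is such a $\psi$, of finite energy, for which $U=\Phi+\psi$ is harmonic off the fixed side. The mean square of $\psi$ on each dyadic annulus is bounded. The interior estimates therefore give $\psi=O(1)$ and $\nabla\psi=O(1/\rho)$.

If $d$ denotes the distance to the fixed side, it follows that $U\ge c\,d\rho^{-2/3}$ for large $\rho$. The maximum principle makes $U$ positive everywhere off that side. Put $c_5=\nabla^2U(b)>0$.

Suppose that $f$ is harmonic in the wedge out to a large radius $2s$, vanishes on the fixed side, and satisfies $|f|\le m$. At radius $s$ the gradient estimate gives $|f|\le Cmd/s\le C'ms^{-1/3}U$. The maximum principle extends this inequality inward, so
$$|\nabla^2f(b)|\le C''ms^{-1/3}.\tag{11}$$
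Apply (11) at $b_j$, with $s=\eta n$ for a small fixed $\eta$, to
$$f=h_i-h_i(b_j)-n^{-1/3}\mu_j(H_i)\,U.$$
By (10), uniform convergence, and the maximum principle, we may take $m=O(\eta)+o(1)$. Hence $\limsup|n^{1/3}M_{ji}-c_5\mu_j(H_i)|=O(\eta^{2/3})$. Let $\eta\to0$. ∎

Theorems 1–3 lead to the quantity
$$F(P)=\det\Delta_P\cdot\bigl|\det\bigl(\mu_j(H_i)\bigr)_{1\le i,j\le k}\bigr|.$$
Each factor separately involves the periods of a hyperelliptic curve. Their product is elementary.

**Theorem 4.** *$F(P)=\kappa'\,\Psi(P)$, where $\kappa'>0$ depends only on the cyclic sequence of corner types.*

**Proof.** Use $\varphi$ to transfer everything to the upper half-plane, and let $Y(z)^2=\prod(z-x_j)$, the product being over the $2k+2$ white corners. Let $H$ be admissible. Then $\partial_zH$ is imaginary on fixed arcs and real on free arcs. It is $O(|z-x_j|^{-1/2})$ at white corners, regular at black corners, and $O(z^{-2})$ at infinity. By reflection, $Y\partial_zH$ is a polynomial of degree less than $k$.

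At a reflex corner $\rho^{1/3}$ is asymptotically proportional to $|z-x_j|^{1/2}$. So $\mu_j(H)$ is a nonzero multiple of the value of this polynomial there. If all $k$ numbers $\mu_j(H)$ vanish, $H$ must be constant. Thus $F(P)\ne0$, and there are linear combinations $H^1,\dots,H^k$ of $H_1,\dots,H_k$ with $\mu_l(H^j)=\delta_{lj}$.

Let $\Lambda$ be a vertical chord of $P$, oriented upward, that joins two horizontal sides and avoids the corners and $\varphi(\infty)$. Cut $P$ along $\Lambda$ and insert a strip of width $t$. A dot will denote the derivative at $t=0$. We compute $(\log F)^{\textstyle\cdot}$ and $(\log\Psi)^{\textstyle\cdot}$ and show that they agree.

*The derivative of $F$.* Write $w=x+iy$ for the coordinate on $P$. Inserting the strip amounts to using the metric $(1+t\eta(x))^2dx^2+dy^2$ in a thin rectangle around $\Lambda$, where $\eta$ is a smooth bump with integral $1$. The derivative of the Dirichlet form is
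$$Q(f,g)=\iint\eta\,(f_yg_y-f_xg_x).$$
For a kernel $N(w,w')$, let $Q[N]$ be the integral of $\eta\,(\partial_y\partial_{y'}-\partial_x\partial_{x'})N$ over the diagonal. For real $N$, the differential operator here equals $-4\operatorname{Re}\partial_w\partial_{w'}$. Let $\mathcal G$ be the Green's function of $\Delta_P$, and let $\mathcal G_0=-\frac1{2\pi}\log|w-w'|$. We claim that
$$(\log\det\Delta_P)^{\textstyle\cdot}=Q[\mathcal G-\mathcal G_0].\tag{12}$$

The left side is the value at $s=0$ of the continuation of $\sum\lambda_j^{-s-1}\dot\lambda_j$. For a normalized eigenfunction $\psi_j$ we have $\dot\lambda_j=Q(\psi_j,\psi_j)-\lambda_j\iint\eta\psi_j^2$. Near $\Lambda$, the heat kernel at a small time $\tau$ is the plane kernel plus its images in the two horizontal sides, up to exponentially small terms. Integrated against $\eta$ on the diagonal, these kernels produce multiples of $\tau^{-1}$ and $\tau^{-1/2}$ but no constant. So the second part of $\dot\lambda_j$ contributes nothing at $s=0$.

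The first part contributes the finite part of $\int_0^\infty Q[e^{-\tau\Delta_P}]\,d\tau$. The plane kernel is annihilated by $Q$. On an image kernel the operator in $Q$ acts as $\partial_\tau$, so the integral from $\tau_0$ to $\infty$ is a multiple of $\tau_0^{-1/2}$ up to exponentially small terms, and its finite part is zero. What remains is $Q$ of $\mathcal G-\mathcal G_0$ with the two images of $\mathcal G_0$ removed. These images are annihilated by $\partial_w\partial_{w'}$, and (12) follows.

An admissible function with unchanged values on the fixed arcs varies by $\dot H(w')=-Q(\mathcal G(\cdot,w'),H)$. Put $V_j(w)=\mu_j(\mathcal G(w,\cdot))$. The metric is unchanged near the corners, so the logarithmic derivative of $\det(\mu_j(H_i))$ is $-\sum_jQ(V_j,H^j)$. Together with (12) this gives
$$(\log F)^{\textstyle\cdot}=Q[\widetilde{\mathcal G}-\mathcal G_0],\qquad\widetilde{\mathcal G}(w,w')=\mathcal G(w,w')-\sum_jV_j(w)H^j(w').\tag{13}$$

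As a function of $w'$, the kernel $\widetilde{\mathcal G}$ is admissible apart from its logarithmic pole, and it is killed by every $\mu_j$. These properties determine its gradient, by the first two paragraphs of the proof. Let $g(z)$ be the product of $(z-x_j)^{-\beta_j}$ over the white corners, times a constant that makes it real on the fixed arcs. Then
$$\partial_{z'}\widetilde{\mathcal G}=-\frac{g(z')}{4\pi}\left(\frac1{g(z)\,(z'-z)}-\frac1{\overline{g(z)}\,(z'-\bar z)}\right).\tag{14}$$
Indeed, the right side has the correct pole. It is imaginary on fixed arcs and real on free arcs, it vanishes at the white reflex corners, and it is $O(z'^{-2})$ at infinity.

Put $q=g'/g$ and $p=\varphi''/\varphi'$. As $z'\to z$ we have
$$-4\pi\,\partial_z\partial_{z'}\widetilde{\mathcal G}=\frac1{(z'-z)^2}+\frac{q'-q^2}2+o(1),\qquad
-4\pi\,\partial_z\partial_{z'}\mathcal G_0=\frac1{(z'-z)^2}+\frac{p'-p^2/2}6+o(1).$$
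For a real rational function $f$ with poles among the $x_j$, define
$$\langle f\rangle=\frac1\pi\operatorname{Im}\int_{\varphi^{-1}(\Lambda)}\frac{f(z)\,dz}{\varphi'(z)}.$$
Since $\varphi'$ is real at the ends of the path, $\langle f\rangle$ is unchanged when the chord is moved slightly. For the same reason $\langle f'\rangle=\langle pf\rangle$, because $(f/\varphi')'=(f'-pf)/\varphi'$.

Along the chord $dy=-i\varphi'\,dz$, so (13) becomes
$$(\log F)^{\textstyle\cdot}=\Bigl\langle\frac{q'-q^2}2-\frac{p'}6+\frac{p^2}{12}\Bigr\rangle.$$
Now $p=-\sum\beta_j/(z-x_j)$, and $q=\frac12p+m$ with $m=\frac14\sum\varepsilon_j/(z-x_j)$. Using $\langle q'\rangle=\langle pq\rangle$ and $\langle p^2\rangle=\langle p'\rangle$, we obtain
$$(\log F)^{\textstyle\cdot}=\Bigl\langle\frac{p'}{24}-\frac{m^2}2\Bigr\rangle.\tag{15}$$

*The derivative of $\Psi$.* Let $\varphi_t$ be the map for the stretched polygon, in which the part to the right of $\Lambda$ has been translated by $t$. Let $\chi$ be $1$ on the preimage of that part and $0$ elsewhere. Then
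$$\varphi_t\bigl(z+tv(z)+o(t)\bigr)=\varphi(z)+t\chi(z),\qquad v=(\chi-\dot\varphi)/\varphi'.$$
The function $v$ is holomorphic off the chord, real on the real axis, and regular at the $x_j$. It jumps by $1/\varphi'$ when the chord is crossed from left to right. The Möbius freedom in $\varphi_t$ lets us make $v=O(1/z)$ at infinity. Then $v$ is a Cauchy integral over the chord and its mirror image, and for real $\xi$ we get
$$v(\xi)=-\Bigl\langle\frac1{z-\xi}\Bigr\rangle.$$

We have $\dot x_j=v(x_j)$. Comparing the expansions of $\varphi_t$ and $\varphi$ at infinity gives $\dot A=0$. Near $x_j$ we have $|\varphi'(z)|\sim\ell_j|z-x_j|^{-\beta_j}$, so $(\log\ell_j)^{\textstyle\cdot}=-(1-\beta_j)v'(x_j)$. The exponent of $\ell_j$ in (2), multiplied by $1-\beta_j$, is $\beta_j/24-1/32$ for both values of $\beta_j$. Therefore
$$(\log\Psi)^{\textstyle\cdot}=\Bigl\langle\sum_j\frac{\beta_j/24-1/32}{(z-x_j)^2}-\sum_{i<j}\frac{\varepsilon_i\varepsilon_j}{16(z-x_i)(z-x_j)}\Bigr\rangle=\Bigl\langle\frac{p'}{24}-\frac{m^2}2\Bigr\rangle,$$
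which is (15). A quarter turn gives the same conclusion for horizontal chords.

*Conclusion.* Nothing in this proof requires $\varphi$ to be injective. So we may let $P$ range over the flat disks given by all values of $A$ and $x_j$ with the prescribed cyclic sequence of corners and with horizontal and vertical sides. Up to quarter turns this family is connected.

For a polygon in general position, the vertical chords from the reflex corners cut it into rectangles that are joined in the pattern of a tree. Their widths are local coordinates for the positions of the vertical sides, up to translation. The same holds for horizontal chords and horizontal sides. Thus our deformations span all directions, and $F/\Psi$ is locally constant at such polygons. By continuity it is constant on the family. ∎

We can now collect the pieces.

**Corollary 1.** *Formula (3) holds. In particular, a balanced board with $r$ reflex corners has*
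$$Z(R)\sim C\,n^{-r/18}\exp\Bigl(\frac G\pi\operatorname{area}(R)-\sigma\operatorname{per}(R)\Bigr)$$
*domino tilings, with $C>0$. The exponent does not depend on the colors of the corners.*

**Proof.** Dilating $P$ by $n$ multiplies each $\mu_j(H_i)$ by $n^{-1/3}$. Since $F(P)\ne0$, Theorems 1–3 give
$$Z(R)\sim e^{c_4}c_5^k\,F(nP)\exp\bigl(c_1\operatorname{area}(R)+c_2\operatorname{free}(R)+c_3\operatorname{fixed}(R)\bigr).$$
By Theorem 4 and the continuity of $\Psi$, we have $F(nP)\sim2^{r/18}\kappa'\,\Psi(R)$.

A rectangle of even width and odd height has one free and one fixed vertical side. Its horizontal sides are both free or both fixed, and shifting it up by one cell exchanges these cases without changing $Z$. Hence $c_2=c_3$. Comparison with (1) gives $c_1=G/\pi$ and $c_2=-\sigma$. ∎

For example, the L made of three $2n\times2n$ squares has asymptotically a constant times $n^{-1/18}e^{12Gn^2/\pi-16\sigma n}$ tilings.

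Knuth's note [15] shows that the two parity classes of an odd-by-odd checkerboard have spanning tree counts in the ratio $4$. For tilings, the effect of parity on a board of any shape can be read off from (2).

**Corollary 2.** *Let $R$ and $R'$ be balanced boards that both approximate $2nP$, with corner signs $\varepsilon_j$ and $\varepsilon_j'$. After the exponential factors in (3) are removed, $Z(R)/Z(R')$ tends to*
$$\frac{\kappa(R)}{\kappa(R')}\prod_{i<j}|x_i-x_j|^{(\varepsilon_i\varepsilon_j-\varepsilon'_i\varepsilon'_j)/16},$$
*which is a conformal invariant of the polygon with its corners marked.* ∎

**Corollary 3.** *Let a simple grid path with $t$ turns cut $R$ into two balanced boards, each approximating a dilated polygon as above. Suppose that its ends are not corners of $R$. The probability that no domino of a random tiling crosses the path is asymptotic to $C\,n^{-t/18}e^{-2\sigma l}$, where $l$ is the length of the path and $C>0$.*

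**Proof.** Together the two pieces have $t$ more reflex corners than $R$, and $2l$ more perimeter. Apply Corollary 1 three times. ∎

One can also keep track of the directions of the dominoes, as [7] and [15] do for the edges of Aztec diamonds. Give horizontal dominoes weight $u>0$ and vertical dominoes weight $v$, where by homogeneity $uv=1$. In the proof of Theorem 1, multiply the row of $D$ that belongs to an edge by $u$ or $v$, according as the edge is horizontal or vertical. Divide the same row of $C$ and $S$ by that number. The theorem then holds with conductances $u^2$ and $v^2$, after its right side is divided by the product of these multipliers. The logarithm of that product is a linear function of the side lengths and the corner counts.

The new energy is the Dirichlet integral of the interpolant when cells are drawn with width $v$ and height $u$. So the proofs of Theorems 2 and 3 apply to the board drawn in that way, with separate constants for the two directions, and Theorem 4 is unaffected. The generating function therefore satisfies (3), with $\Psi$ evaluated on the stretched board and with the area and side constants of the weighted rectangle. The factor $\kappa$ now depends also on $u$ and on the directions of the sides.

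Some questions remain. The proof does not evaluate $\kappa$, and I do not know whether it is simply the constant for rectangles times the $r$th power of a universal number. Boards with holes are not covered. Neither are boards with long diagonal sides, where frozen regions can appear as they do in the Aztec diamond.

&nbsp;

**Acknowledgements.** Theorem 1 extends Temperley's correspondence between tilings and trees [18]. Trees with alternating boundary conditions were related to such boards by Berestycki and Liu [2], and the mixed boundary problem behind (14) appears in [17]. Theorem 2 adapts the heat kernel method of Izyurov and Khristoforov [12], and its conclusion goes back to Duplantier and David [5] for rectangles. The variational method of Theorem 4 is modeled on [14] and [16]. The product (2) is what one would guess from a Gaussian free field, by combining the corner exponents of Cardy and Peschel [3] and the polygon determinants of Aurell and Salomonson [1] with a jump of the boundary height at each corner.

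### References

[1] E. Aurell and P. Salomonson, "On functional determinants of Laplacians in polygons and simplicial complexes," *Communications in Mathematical Physics* **165** (1994), 233–259.

[2] N. Berestycki and M. Liu, "Piecewise Temperleyan dimers and a multiple SLE$_8$," preprint (2023).

[3] J. L. Cardy and I. Peschel, "Finite-size dependence of the free energy in two-dimensional critical systems," *Nuclear Physics* **B300** (1988), 377–392.

[4] H. Cohn, R. Kenyon, and J. Propp, "A variational principle for domino tilings," *Journal of the American Mathematical Society* **14** (2001), 297–346.

[5] B. Duplantier and F. David, "Exact partition functions and correlation functions of multiple Hamiltonian walks on the Manhattan lattice," *Journal of Statistical Physics* **51** (1988), 327–434.

[6] T. Dupont and R. Scott, "Polynomial approximation of functions in Sobolev spaces," *Mathematics of Computation* **34** (1980), 441–463.

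[7] N. Elkies, G. Kuperberg, M. Larsen, and J. Propp, "Alternating-sign matrices and domino tilings," *Journal of Algebraic Combinatorics* **1** (1992), 111–132 and 219–234.

[8] A. E. Ferdinand, "Statistical mechanics of dimers on a quadratic lattice," *Journal of Mathematical Physics* **8** (1967), 2332–2339.

[9] S. Finski, "Spanning trees, cycle-rooted spanning forests on discretizations of flat surfaces and analytic torsion," *Mathematische Zeitschrift* **301** (2022), 3285–3343.

[10] R. L. Greenblatt, "Discrete and zeta-regularized determinants of the Laplacian on polygonal domains with Dirichlet boundary conditions," *Journal of Mathematical Physics* **64** (2023).

[11] P. Grisvard, *Elliptic Problems in Nonsmooth Domains* (Boston: Pitman, 1985).

[12] K. Izyurov and M. Khristoforov, "Asymptotics of the determinant of discrete Laplacians on triangulated and quadrangulated surfaces," *Communications in Mathematical Physics* **394** (2022), 531–572.

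[13] P. W. Kasteleyn, "The statistics of dimers on a lattice, I," *Physica* **27** (1961), 1209–1225.

[14] R. Kenyon, "The asymptotic determinant of the discrete Laplacian," *Acta Mathematica* **185** (2000), 239–286.

[15] D. E. Knuth, "Aztec diamonds, checkerboard graphs, and spanning trees," *Journal of Algebraic Combinatorics* **6** (1997), 253–257.

[16] A. Kokotov and D. Korotkin, "Tau-functions on spaces of Abelian differentials and higher genus generalizations of Ray–Singer formula," *Journal of Differential Geometry* **82** (2009), 35–100.

[17] M. Russkikh, "Dimers in piecewise Temperleyan domains," *Communications in Mathematical Physics* **359** (2018), 189–222.

[18] H. N. V. Temperley, "Enumeration of graphs on a large periodic lattice," in *Combinatorics*, London Mathematical Society Lecture Note Series **13** (1974), 155–159.

[19] H. N. V. Temperley and M. E. Fisher, "Dimer problem in statistical mechanics—an exact result," *Philosophical Magazine* **6** (1961), 1061–1063.
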